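\documentclass[final,1p,times]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ra}{\rightarrow}
\newcommand{\p}{\partial}
\newcommand{\f}{\frac}
\newcommand{\ep}{\epsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\stat}[2]{\par\medskip\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\par\medskip}
\newcommand{\step}[1]{\par\medskip{\it #1}\par\smallskip}

\begin{document}

\begin{frontmatter}

\title{Quantization for the $n$-Laplace equation with critical exponential growth,
without a sign condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded sequences of solutions to $n$-Laplace equations with critical
exponential growth on a compact Riemannian $n$-manifold lose energy only in integer multiples of
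$n^{n-1}|\mathbb{S}^{n-1}|$. The result holds for every $n\geq 2$, allows the solutions to change sign,
and comes with a strong decomposition into the weak limit and finitely many Moser functions.
It yields the quantization for the Dirichlet problem as well. For nonnegative solutions on a closed
manifold, under a further condition met by the Trudinger-Moser nonlinearity, we show that blow-up forces
the weak limit to vanish. This extends two-dimensional results for nonnegative solutions
by Druet \cite{Druet}, Yang \cite{Yang}, and De Marchis-Malchiodi-Martinazzi-Thizy \cite{DMMT}.
\end{abstract}

\end{frontmatter}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $(M,g)$ be a connected compact Riemannian manifold without boundary, of dimension $n\geq 2$.
The manifold is smooth, but the metric is only required to be Lipschitz, which will let us reach
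boundary value problems by doubling. We write $d_g$ for the distance, $dv_g$ for the volume element,
$\Delta_{n,g}u=-{\rm div}_g(|\nabla_gu|^{n-2}\nabla_gu)$, and
$$p=\f{n}{n-1},\qquad \omega=|\mathbb{S}^{n-1}|,\qquad \Lambda=n^{n-1}\omega .$$
Thus $p=2$ and $\Lambda=4\pi$ on a surface. We consider continuous functions $f_k:M\times\R\ra\R$
with the following properties.

\medskip
\noindent (F1) $f_k\ra f_\infty$ locally uniformly on $M\times\R$.

\smallskip
\noindent (F2) There is $t_0>0$ such that, for $|t|\geq t_0$, $f_k$ is $C^1$ in $t$ and $tf_k(x,t)>0$. Moreover
$$\f{\p_tf_k(x,t)}{|t|^{p-2}t\,f_k(x,t)}\ra p\quad{\rm as}\quad |t|\ra\infty,\quad\hbox{uniformly in $x$ and $k$.}$$

\noindent (F3) $|f_k(x,t)-f_k(y,t)|\leq C d_g(x,y)(1+|f_k(y,t)|)$ for all $x,y,t$ and $k$.

\medskip
No symmetry in $t$ is assumed. The model, which comes from the Trudinger-Moser inequality
\cite{Moser,Trudinger}, is
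\be\label{model} f_k(x,t)=\lambda_kH(x)|t|^{p-2}te^{|t|^p},\ee
where $H$ is positive and Lipschitz, and $0<\lambda_k\ra\lambda_\infty\geq0$. Let $\tau_k\ra\tau_\infty$ in
$C^0(M)$, and let $u_k\in W^{1,n}(M)$ be weak solutions of
\be\label{eq}\Delta_{n,g}u_k+\tau_k|u_k|^{n-2}u_k=f_k(x,u_k)\quad{\rm in}\quad M.\ee
With $F_k(x,t)=\int_0^tf_k(x,s)ds$, these are the critical points of
$$J_k(u)=\f1n\int_M\left(|\nabla_gu|^n+\tau_k|u|^n\right)dv_g-\int_MF_k(x,u)dv_g.$$
We define $F_\infty$ and $J_\infty$ in the same way. The Moser function of height $\gamma>0$ centered at $y\in M$ is
$$m_{y,\gamma}(x)=\min\left\{\gamma,\ n\gamma^{1-p}\log^+\f1{d_g(x,y)}\right\}.$$
Our first result describes the loss of compactness.

\stat{Theorem 1.1}{Let $n\geq2$, assume {\rm (F1)-(F3)}, and let $(u_k)$ be a sequence of solutions of
(\ref{eq}), of arbitrary sign, which is bounded in $W^{1,n}(M)$. After passing to a subsequence, there exist a weak
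solution $u_\infty\in C^1(M)$ of
\be\label{limit}\Delta_{n,g}u_\infty+\tau_\infty|u_\infty|^{n-2}u_\infty=f_\infty(x,u_\infty)\quad{\rm in}\quad M,\ee
an integer $N\geq0$ and, for $1\leq j\leq N$, signs $\sigma_j=\pm1$, points $x_{j,k}\in M$ and heights
$\gamma_{j,k}\ra\infty$ with the following properties.

\smallskip
\noindent $(i)$ If $N_\pm$ is the number of indices with $\sigma_j=\pm1$, then
$$\int_M|\nabla_gu_k^\pm|^ndv_g\ra\int_M|\nabla_gu_\infty^\pm|^ndv_g+N_\pm\Lambda,\qquad
J_k(u_k)\ra J_\infty(u_\infty)+\f{N\Lambda}{n}.$$

\noindent $(ii)$ For $i\neq j$, either $\gamma_{i,k}/\gamma_{j,k}$ tends to $0$ or to $\infty$, or it has a finite positive
limit and $\log d_g(x_{i,k},x_{j,k})=o(\gamma_{j,k}^p)$.

\smallskip
\noindent $(iii)$ $u_k-u_\infty-\sum_{j=1}^N\sigma_jm_{x_{j,k},\gamma_{j,k}}\ra0$ strongly in $W^{1,n}(M)$.

\smallskip
\noindent $(iv)$ If $N=0$, then $u_k\ra u_\infty$ in $C^1(M)$.}

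When $\tau_\infty>0$, the boundedness of $(u_k)$ follows from $\sup_kJ_k(u_k)<\infty$; see Section 2.
The case $n=2$, $u_k\geq0$ of $(i)$ and $(iv)$ therefore contains Theorem 1.1 of Yang \cite{Yang}. Indeed, the hypotheses
(H1), (H2) and (H4) of that paper imply (F1)-(F3) for the odd extension of $f_k$.

For nonnegative solutions we can often say more: the weak limit and the bubbles do not coexist.

\stat{Theorem 1.2}{In Theorem 1.1, suppose in addition that $u_k\geq0$, $\tau_\infty>0$, and
$f_k=\lambda_kf$ on $M\times[0,\infty)$. Here $0<\lambda_k\ra\lambda_\infty\in[0,\infty)$, and $f\geq0$ satisfies

\smallskip
\noindent {\rm (F4)} $\p_t\log f(x,t)=pt^{p-1}+o(t^{p-2})$ as $t\ra+\infty$, uniformly in $x$.

\smallskip
\noindent If $N\geq1$, then $u_\infty\equiv0$. Consequently
$\int_M(|\nabla_gu_k|^n+\tau_ku_k^n)dv_g\ra N\Lambda$.}

Condition (F4) holds for (\ref{model}). We record two consequences of these theorems.

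\stat{Corollary 1.3}{Let $\overline\Omega$ be a smooth connected compact Riemannian $n$-manifold with smooth boundary,
for instance the closure of a smooth bounded domain of $\R^n$. Let $\tau_k\ra\tau_\infty$ in $C^0(\overline\Omega)$, and let $f_k$ be odd in $t$
and satisfy {\rm (F1)-(F3)} on $\overline\Omega$. If $(u_k)$ is a bounded sequence in $W_0^{1,n}(\Omega)$
of solutions of (\ref{eq}) in $\Omega$, then a subsequence converges weakly to a solution $u_\infty \in W_0^{1,n}(\Omega)$ of (\ref{limit}) in $\Omega$, and
$$\int_\Omega|\nabla_gu_k|^ndv_g\ra\int_\Omega|\nabla_gu_\infty|^ndv_g+N\Lambda$$
for some integer $N\geq0$. If $N=0$, the convergence holds in $C^1(\overline\Omega)$.}

\stat{Corollary 1.4}{Let $\tau>0$ be continuous and $H>0$ be Lipschitz on $M$. If $\beta>0$ is not an integer multiple of $\Lambda$,
then the positive functions $u$ which satisfy, for some $\lambda>0$,
$$\Delta_{n,g}u+\tau u^{n-1}=\lambda Hu^{p-1}e^{u^p}\quad{\rm in}\quad M,\qquad\int_M\left(|\nabla_gu|^n+\tau u^n\right)dv_g=\beta,$$
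form a compact subset of $C^1(M)$.}

Let us place these results among earlier ones. For positive solutions in a planar domain, Adimurthi and Struwe
\cite{AS} analyzed low energy levels, and Druet \cite{Druet} proved the quantization at all levels. Yang \cite{Yang}
carried Druet's theorem over to closed surfaces. Related results are due to Lamm, Robert and Struwe \cite{LRS} for a
heat flow, and to Struwe \cite{Struwe} and Martinazzi and Struwe \cite{MS} for equations of higher order.
Costa and Tintarev \cite{CT} showed that general Palais-Smale sequences are not quantized.

For the model nonlinearity in dimension two much more is now known. Druet and Thizy \cite{DT} proved that positive
blowing-up solutions in a domain have weak limit zero, and located the concentration points.
De Marchis, Malchiodi, Martinazzi and Thizy \cite{DMMT} proved the vanishing of the weak limit on closed surfaces.
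They obtained Corollary 1.4 for $n=2$ and smooth data, even at the levels $\beta\in4\pi\mathbb{N}$, together with existence
for all $\beta>0$. We do not address these last two questions. Further developments concern non-simply connected
domains \cite{MMT}, conical singularities \cite{ChenLi} and a priori energy bounds \cite{HWZ}.
Mancini and Thizy \cite{MT} constructed positive blowing-up solutions in the disk with nonzero weak limit for
nonlinearities equal to $\lambda_k te^{t^2-at}$ for large $t$, where $a>0$. In that example
$\p_t\log f=2t-a+o(1)$, so (F4) fails by the smallest margin.

The results just described concern semilinear equations and solutions of one sign. For the $n$-Laplacian with $n\geq3$,
Adimurthi and Yang \cite{AY} obtained an energy inequality, and the quantization for the Dirichlet problem
was posed as an open question in the introduction of \cite{Yang}. Corollary 1.3 answers it. For sign-changing solutions in the plane, quantization
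was known for radial solutions, by Grossi and Naimen \cite{GN} and Naimen \cite{Naimen}, and for particular families
\cite{GMNP,MT}. The solutions of \cite{GN} show that bubbles of both signs can pile up at one point over a nonzero weak limit.
To our knowledge, Theorem 1.1 is new for $n\geq3$ even when $u_k>0$, and for $n=2$ when the $u_k$ change sign
and are not radial. Theorem 1.2 appears to be new for all $n\geq3$.

Two obstacles prevent us from following \cite{Druet,Yang}. For $n\geq3$ the spherical mean of $u_k$ does not satisfy a usable
ordinary differential equation. Without a sign condition this mean is not monotone, and a bubble lying inside one of the opposite sign
might act as a singular source and change its mass. We proceed as follows. First we show that energy
concentrates only at finitely many orders of magnitude of $|u_k|$. Next we prove a gradient estimate in terms of the logarithm of the
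scale, which does not see the sign. The monotonicity of the operator then replaces the differential equation on necks. Finally, the decay along necks shows that
neighboring bubbles of comparable heights have the same sign, and a Pohozaev identity shows that they cannot be neighbors at all.
No classification of entire solutions is used.

Several ingredients are borrowed. The pair of weighted estimates in Section 3, and the idea of following the decay of a bubble
down to a small fraction of its height, go back to Druet \cite{Druet}; see also \cite{LRS,MS,Yang}. The truncations in
Lemma 3.1 come from the theory of equations with $L^1$ data \cite{BG}. Computing masses and excluding clusters by a Pohozaev identity is classical
for Liouville equations; see \cite{Li}, and \cite{EM} for the $n$-Laplacian. Moser functions appear as
concentration profiles in \cite{AT,CT}. The proof of Theorem 1.2 combines Ding's isoperimetric argument
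(see \cite{CL,Esposito}), in the form given by Talenti's method \cite{Talenti}, with Picone's inequality \cite{AH}.

Section 2 contains the basic bounds and the selection of the orders of magnitude. Section 3 is devoted to the gradient estimate.
Bubbles are defined and their masses computed in Section 4, and in Section 5 we show that they carry all of the concentration.
Theorem 1.1 is proved in Section 6, and the remaining statements in Section 7.

The letters $C$ and $c$ denote positive constants independent of $k$. Subsequences are not relabeled.
Geodesic balls are written $B_r(y)$ and Euclidean balls $\B_r(y)$. We often use the identities $1/p+1/n=1$ and
$p-1=p/n=1/(n-1)$.

\section{Weak convergence}

We begin with the standard facts that we need. Since $g$ is Lipschitz, ${\rm vol}(B_r(y))=\omega r^n/n+O(r^{n+1})$. Hence,
uniformly in $y\in M$ and $0<a<b\leq1$,
\be\label{vol}\int_{B_b(y)\setminus B_a(y)}d_g(x,y)^{-n}dv_g=\omega\log\f ba+O(1).\ee
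Also $|\nabla_gd_g(\cdot,y)|\leq1$ almost everywhere. By Trudinger's inequality \cite{Trudinger}, there is $\alpha_0>0$ such that
\be\label{TM}\int_Me^{\alpha_0|v|^p}dv_g\leq C\quad{\rm whenever}\quad\|v\|_{W^{1,n}(M)}\leq1,\ee
and $e^{|v|^p}\in L^s(M)$ for all $v\in W^{1,n}(M)$ and $s<\infty$.

We use the following regularity theory \cite{DiB,Lieberman,Serrin,Tolksdorf}. A weak solution $v\in W^{1,n}$ of $\Delta_{n,g}v=h$
is locally bounded if $h\in L^s$ for some $s>1$. Moreover there are $\rho_0\in(0,e^{-2})$ and $\alpha_1\in(0,1)$ such that, if $\rho\leq\rho_0$ and $h$
is bounded on $B_\rho=B_\rho(y)$, then
\be\label{reg}\rho\|\nabla_gv\|_{L^\infty(B_{\rho/2})}+\rho^{1+\alpha_1}[dv]_{C^{\alpha_1}(B_{\rho/2})}
\leq C\|\nabla_gv\|_{L^n(B_\rho)}+C\left(\rho^n\|h\|_{L^\infty(B_\rho)}\right)^{\f1{n-1}}.\ee

\stat{Lemma 2.1}{For every $\eta>0$ there are $t_\eta$ and $C_\eta$ such that, for all $x$ and $k$:

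\noindent $(i)$ if $st>0$ and $t_\eta\leq|s|\leq|t|$, then
$$e^{(1-\eta)(|t|^p-|s|^p)}\leq\f{f_k(x,t)}{f_k(x,s)}\leq e^{(1+\eta)(|t|^p-|s|^p)};$$
$(ii)$ $|f_k(x,t)|\leq C_\eta e^{(1+\eta)|t|^p}$ for all $t$;

\noindent $(iii)$ $\big|pF_k(x,t)-|t|^{1-p}|f_k(x,t)|\big|\leq\eta|t|^{1-p}|f_k(x,t)|+C_\eta$ for $|t|\geq1$.}

\pf Integrating (F2) gives $(i)$, and then $(ii)$ follows from (F1). By (F2) we also have
$\p_t(|t|^{1-p}|f_k|)=(p+o(1))f_k$ as $|t|\ra\infty$, uniformly in $x$ and $k$. Integration gives $(iii)$. \epf

In particular every weak solution of (\ref{eq}) is of class $C^1$. Testing (\ref{eq}) with $u_k$ gives
\be\label{test}\int_M\left(|\nabla_gu_k|^n+\tau_k|u_k|^n\right)dv_g=\int_Mu_kf_k(x,u_k)dv_g.\ee
By Lemma 2.1 $(iii)$, $F_k\leq tf_k/(2n)+C$. So an upper bound on $J_k(u_k)$ bounds both sides of (\ref{test}) from above, and
if $\tau_\infty>0$ it bounds $u_k$ in $W^{1,n}(M)$, as claimed in the introduction.

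From now on $(u_k)$ is as in Theorem 1.1. We may assume that $u_k\ra u_\infty$ weakly in $W^{1,n}(M)$, strongly in every
$L^s(M)$ with $s<\infty$, and almost everywhere. We set
$$h_k=f_k(x,u_k)-\tau_k|u_k|^{n-2}u_k,\qquad e_k=1+|u_k|^n+|u_kf_k(x,u_k)|,$$
so that $\Delta_{n,g}u_k=h_k$. Since $tf_k\geq-C$, it follows from (\ref{test}) and Lemma 2.1 that
\be\label{ek}\int_Me_kdv_g\leq C,\qquad e_k\leq Ce^{2|u_k|^p},\qquad(1+|u_k|)|h_k|+|F_k(x,u_k)|\leq Ce_k.\ee

\stat{Lemma 2.2}{For all $0<\rho<1$ and $y\in M$,
\be\label{split}|h_k|\leq C\rho^{-1/2}+C|\log\rho|^{-1/p}e_k\quad{\rm on}\quad M,\ee
\be\label{small}\int_{B_\rho(y)}|h_k|dv_g\leq C|\log\rho|^{-1/p}.\ee}

\pf Where $|u_k|^p\leq|\log\rho|/4$ we have $|h_k|\leq Ce_k\leq C\rho^{-1/2}$. Elsewhere we use $|h_k|\leq Ce_k/|u_k|$.
This proves (\ref{split}), and (\ref{small}) follows by integration. \epf

The next lemma confines the concentration to finitely many ranges of values of $|u_k|$.

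\stat{Lemma 2.3}{After passing to a subsequence, there are finitely many sequences $\theta_{l,k}\ra\infty$, possibly none,
such that all ratios $\theta_{l,k}/\theta_{l',k}$ converge in $[0,\infty]$ and the sets
$E_k=\bigcup_l\{\theta_{l,k}\leq|u_k|<2\theta_{l,k}\}$ satisfy
\be\label{levels}\int_{\{|u_k|\geq t\}\setminus E_k}e_kdv_g\leq Ce^{-t}\quad\hbox{for all $t\geq0$ and all $k$.}\ee}

\pf Let $\ep_0>0$ be small. Call $t\in\{1,2,4,\dots\}$ heavy for $u_k$ if
$$\int_{\{t/2<|u_k|<t\}}|\nabla_gu_k|^ndv_g>\ep_0.$$
The number of heavy values is bounded independently of $k$. Suppose that $t$ is not heavy, and let
$v=\min\{(|u_k|-t/2)^+,t/2\}$. Then $\int_Mv^ndv_g\leq Ct^{-n}\int_Mu_k^{2n}dv_g$, so $\|v\|^n_{W^{1,n}}\leq2\ep_0$
if $t$ is large. Since $v=t/2$ on $\{|u_k|\geq t\}$, (\ref{TM}) gives ${\rm vol}(\{|u_k|\geq t\})\leq Ce^{-10t^p}$ once $\ep_0$ is
fixed small enough. By (\ref{ek}) and $p\leq2$,
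$$\int_{\{t\leq|u_k|<2t\}}e_kdv_g\leq Ce^{8t^p-10t^p}\leq Ce^{-2t}.$$
Along a subsequence, the heavy values form finitely many sequences with convergent ratios, each of which is constant or tends to infinity.
We take for $\theta_{l,k}$ those of the second kind. Summing over the other dyadic values proves (\ref{levels}) for large $t$.
For bounded $t$ it follows from (\ref{ek}). \epf

\section{Gradient estimate}

The estimates of this section play the role of Propositions 1 and 2 of \cite{Druet} and Propositions 3.1 and 4.1 of \cite{Yang}.
Here the gradient estimate comes first, and it is obtained directly.

\stat{Lemma 3.1}{For $y\in M$ and $0<\rho\leq\rho_0$,
$$\int_{B_\rho(y)}|\nabla_gu_k|^ndv_g\leq C|\log\rho|^{-1/p}\mathop{\rm osc}_{B_\rho(y)}u_k.$$}

\pf Let $a$ be the infimum and $b$ the oscillation of $u_k$ on $B_\rho(y)$. Put
$$v=\min\{(u_k-a)^+,b\},\qquad\chi=\min\left\{1,\ \f{2}{|\log\rho|}\log^+\f{\sqrt\rho}{d_g(\cdot,y)}\right\}.$$
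Then $\chi=1$ on $B_\rho(y)$, and $\|\nabla_g\chi\|_{L^n}\leq C|\log\rho|^{-1/p}$ by (\ref{vol}). Testing the equation with $\chi v$ gives
$$\int_M\chi|\nabla_gv|^ndv_g\leq b\int_{B_{\sqrt\rho}(y)}|h_k|dv_g+b\|\nabla_gu_k\|_{L^n}^{n-1}\|\nabla_g\chi\|_{L^n}.$$
We conclude by (\ref{small}). \epf

Define
$$R_k(x)=\min\Big\{\rho_0,\ \min_{y\in M}\big(d_g(x,y)+e_k(y)^{-1/n}\big)\Big\}.$$
This function is positive and $1$-Lipschitz, and $e_k\leq R_k^{-n}$.

\stat{Proposition 3.2}{On $M$ we have
\be\label{grad}R_k|\nabla_gu_k|\leq C|\log R_k|^{-1/n},\qquad|u_k|^p\leq C|\log R_k|.\ee}

\pf Let $G_k$ be the maximum of $R_k|\log R_k|^{1/n}|\nabla_gu_k|$, attained at $y$. Put $\rho=R_k(y)/2$ and $T=|\log\rho|$.
On $B_\rho(y)$ we have $\rho\leq R_k\leq3\rho$. So the oscillation of $u_k$ there is at most $CG_kT^{-1/n}$, and Lemma 3.1 gives
$$\int_{B_\rho(y)}|\nabla_gu_k|^ndv_g\leq CG_kT^{-1}.$$
By (\ref{split}), $\rho^n|h_k|\leq CT^{-1/p}$ on the same ball. Now (\ref{reg}) yields
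$\rho|\nabla_gu_k(y)|\leq C(G_k^{1/n}+1)T^{-1/n}$, that is, $G_k\leq C(G_k^{1/n}+1)$. Hence $G_k$ is bounded.

It follows that, for every $x$, the oscillation of $u_k$ on $B_{R_k(x)/2}(x)$ is bounded. By (\ref{TM}),
$R_k(x)^n\exp\big(c((|u_k(x)|-C)^+)^p\big)\leq C$, which is the second inequality. \epf

\stat{Proposition 3.3}{There is $\rho_1\in(0,\rho_0)$ for which the following holds.

\noindent $(i)$ If $R_k(x)<\rho_1$, there is a ball of radius at most $R_k(x)$ on which the integral of $e_k$ is at least $c$.

\noindent $(ii)$ After passing to a subsequence, there are sets $Z_k=\{z_{1,k},\dots,z_{I,k}\}$, with $I\geq0$ fixed and each
$z_{i,k}$ convergent, such that
\be\label{RZ}R_k(x)\geq\min\{\rho_1,\ d_g(x,Z_k)/2\}\quad\hbox{for all }x\in M.\ee
$(iii)$ If $\mathcal S$ is the set of limits of the $z_{i,k}$, then $u_k\ra u_\infty$ in $C^1_{\rm loc}(M\setminus\mathcal S)$.
Moreover $u_\infty\in C^1(M)$ solves (\ref{limit}).}

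\pf Let $Y_k$ be the set of points $y$ with $R_k(y)=e_k(y)^{-1/n}<\rho_1$. Take $y\in Y_k$ and put $\rho=R_k(y)$.
By (\ref{grad}), $|u_k(y)|^n\leq C|\log\rho|^{n-1}$. So, if $\rho_1$ is small, $|u_kf_k(\cdot,u_k)|\geq\rho^{-n}/2$ at $y$, and both
$|u_k(y)|$ and $|f_k(y,u_k(y))|$ are large. By (\ref{grad}) again, on $B_{\rho/2}(y)$ the function $u_k$ has constant sign and
$|u_k|^p$ has bounded oscillation. Lemma 2.1 $(i)$ and (F3) now give $e_k\geq c\rho^{-n}$ on this ball. Therefore
\be\label{low}\int_{B_{R_k(y)/2}(y)}e_kdv_g\geq c\quad\hbox{for all }y\in Y_k.\ee
If $R_k(x)<\rho_1$, choose $y$ with $R_k(x)=d_g(x,y)+e_k(y)^{-1/n}$. Since $R_k$ is $1$-Lipschitz, $R_k(y)\geq e_k(y)^{-1/n}$.
Thus $y\in Y_k$ and $R_k(x)=d_g(x,y)+R_k(y)$. This proves $(i)$.

Let $Z_k\subset Y_k$ be a maximal set for which the balls in (\ref{low}) are disjoint. Its cardinality is bounded, by (\ref{ek}).
For $x$ and $y$ as above, there is $z\in Z_k$ with
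$$d_g(y,z)\leq\f{R_k(y)+R_k(z)}2\leq R_k(y)+\f{d_g(y,z)}2.$$
Hence $d_g(x,z)\leq d_g(x,y)+2R_k(y)\leq2R_k(x)$, and $(ii)$ follows.

By $(ii)$, $u_k$ and $h_k$ are locally bounded on $M\setminus\mathcal S$, so (\ref{reg}) gives the convergence in $(iii)$. The limit
solves (\ref{limit}) off $\mathcal S$. Since $f_\infty(x,u_\infty)$ belongs to every $L^s$ with $s<\infty$, and points have zero $n$-capacity, it solves
(\ref{limit}) on $M$. Hence it is of class $C^1$. \epf

\section{Multibubble analysis}

\subsection{Levels and scales}

In Sections 4 and 5 we fix a point $x^\ast\in M$ and a chart centered at it with $g_{ij}(0)=\delta_{ij}$. Functions are identified with
their expressions in this chart. We keep in $Z_k$ only the points that converge to $x^\ast$.

A sequence $\theta_k\ra\infty$ is called a {\it level} if every ratio $\theta_{l,k}/\theta_k$ has a limit in $[0,\infty]$. We fix a level and set
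$$U_k=\theta_k^{p-1}u_k,\qquad\nu_k=\theta_kh_k\,dv_g,\qquad\mu_k=|\nu_k|,\qquad\varrho_k(\ep)=e^{-\ep\theta_k^p}.$$
Let $\mathcal L(x,\xi)=\f1n\sqrt{\det g}\,(g^{ij}\xi_i\xi_j)^{n/2}$, ${\bf a}=\nabla_\xi\mathcal L$ and ${\bf a}_0(\xi)=|\xi|^{n-2}\xi$. Then
\be\label{chart}-{\rm div}\,{\bf a}(x,\nabla U_k)=\nu_k,\qquad{\bf a}(x,\xi)\cdot\xi=n\mathcal L(x,\xi),\qquad
|{\bf a}(x,\xi)-{\bf a}_0(\xi)|\leq C|x||\xi|^{n-1}.\ee
We write $\overline v(y,r)$ for the mean of a function $v$ over $\p\B_r(y)$. Given centers $y_k\ra0$, we put
$$d_k(x)={\rm dist}(x,Z_k\cup\{y_k\}).$$
A radius $r$ is {\it exceptional} if $r/2\leq|z-y_k|\leq2r$ for some $z\in Z_k$. The exceptional radii form at most $I$ intervals,
each of logarithmic length $\log4$, which may overlap. For every other radius, $d_k\geq r/2$ on $\p\B_r(y_k)$.

\stat{Lemma 4.1}{Let $\ep>0$, $y_k\ra0$ and ${\bf B}_k=\B_{\varrho_k(\ep)}(y_k)$.

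\noindent $(i)$ For large $k$ we have $\mu_k({\bf B}_k)\leq C_\ep$, and on ${\bf B}_k$
$$|\nabla U_k|\leq C_\ep d_k^{-1},\qquad\theta_k|h_k|\leq C_\ep d_k^{-n}.$$
$(ii)$ There is $K\geq1$, depending only on the level, such that $\mu_k(\{|u_k|>K\theta_k\})\ra0$.
If $0<\kappa\leq(\ep/4)^{1/p}$, then for every $s>0$
$$\theta_k^s\int_{{\bf B}_k\cap\{|u_k|<\kappa\theta_k\}}e_kdv_g\ra0,\qquad\theta_k^s\int_{{\bf B}_k}(1+|u_k|^{n-1})dv_g\ra0.$$
$(iii)$ Let $L\geq1$. For large $k$, all $r\leq\varrho_k(\ep)$ and all $x$ with $|x-y_k|\leq Lr$,
$$|\overline U_k(x,r')-\overline U_k(y_k,r)|\leq C_{\ep,L}\quad{\rm if}\quad r/L\leq r'\leq Lr,$$
$$|U_k(x)-\overline U_k(y_k,r)|\leq C_{\ep,L}\quad{\rm if}\quad d_k(x)\geq r/L.$$}

\pf On ${\bf B}_k$ we have $R_k\geq d_k/4$ by (\ref{RZ}), and $|\log d_k|\geq\ep\theta_k^p$. The function $\rho|\log\rho|^{1/n}$ is increasing on $(0,\rho_0]$.
So $(i)$ follows from (\ref{small}), (\ref{grad}), and (\ref{split}) with $\rho=d_k(x)$.

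Choose $K$ larger than twice every finite limit of $\theta_{l,k}/\theta_k$, and recall that $\theta_k|h_k|\leq C\theta_ke_k/|u_k|$.
The part of $\{|u_k|>K\theta_k\}$ outside $E_k$ has vanishing $\mu_k$-mass by (\ref{levels}). On the part inside $E_k$, $\theta_k/|u_k|\ra0$ uniformly.
This proves the first assertion of $(ii)$. The second follows from $e_k\leq Ce^{\ep\theta_k^p/2}$ on $\{|u_k|<\kappa\theta_k\}$,
and the third from H\"older's inequality.

By $(i)$, applied with $\ep/2$, we have $\int_{\B_{3Lr}(y_k)}|\nabla U_k|dx\leq C_{\ep,L}r^{n-1}$. By the Poincar\'e and trace inequalities in $W^{1,1}$, the means of $U_k$
over all balls and spheres in $\B_{3Lr}(y_k)$ with radius at least $r/(2L)$ differ by at most $C_{\ep,L}$. If $d_k(x)\geq r/L$, then $U_k$ has bounded oscillation on
$\B_{r/(2L)}(x)$. This gives $(iii)$. \epf

A {\it scale} is a sequence $(y_k,\rho_k)$, possibly defined only along a subsequence, such that $y_k\ra0$ and $0<\rho_k\leq\varrho_k(\ep)$ for some $\ep>0$ and all large $k$.
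Along a subsequence, the images of $\mu_k$ under $x\mapsto(x-y_k)/\rho_k$ converge vaguely to a finite measure $\mu^\ast$ on $\R^n$. We call it a {\it limit measure}
at this scale. We may also assume that the images of the points of $Z_k\cup\{y_k\}$ converge or tend to infinity, and we let $S^\ast$ be the finite set of their limits.
By Lemma 4.1 $(i)$, $\mu^\ast$ has a locally bounded density off $S^\ast$. In particular its atoms lie in $S^\ast$.

A diagonal argument shows the following. If $\zeta\in\R^n$ and $L_k\ra\infty$ slowly enough, then $(y_k,L_k^2\rho_k)$ is a scale and, for $i=1,2$,
\be\label{diag}\mu_k\big(\B_{L_k^i\rho_k}(y_k)\big)\ra\mu^\ast(\R^n),\qquad
\mu_k\big(\B_{\rho_k/L_k^i}(y_k+\rho_k\zeta)\big)\ra\mu^\ast(\{\zeta\}).\ee

\subsection{Necks and the Pohozaev identity}

The following lemma is our substitute for the equation of the spherical mean.

\stat{Lemma 4.2}{Let $0<a<b$, $\ell=\log(b/a)$ and $A=\B_b(y)\setminus\B_a(y)$, with $\overline{\B_b(y)}$ inside the chart. Suppose that $q\in\R$, $C_0\geq1$ and $\delta\in(0,1)$ satisfy
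$$|q|+\mu_k(A)+\sup_{x\in A}|x-y||\nabla U_k(x)|\leq C_0,\qquad|y|+b\leq\delta,$$
$$\big|\nu_k(\B_r(y))-\omega|q|^{n-2}q\big|\leq\delta\quad\hbox{for all }r\in[a,b].$$
Then
\be\label{neck1}\int_A\Big|\nabla U_k+q\f{x-y}{|x-y|^2}\Big|^ndx\leq C(1+\delta\ell),\ee
\be\label{neck2}\big|\overline U_k(y,b)-\overline U_k(y,a)+q\ell\big|\leq C\delta^{1/n}\ell+C_\delta.\ee
Here $C$ depends only on $C_0$, $n$ and $g$, and $C_\delta$ depends also on $\delta$.}

\pf Write $r=|x-y|$, $P=-q\log r$ and $W=U_k-P$. Split $W=W_1+W_2$, where
$$W_1=U_k-\overline U_k(y,r),\qquad W_2=\overline U_k(y,r)-P.$$
Then $|W_1|\leq C$ and $|\nabla W_1|+|\nabla W_2|\leq C/r$ on $A$. Integration by parts and (\ref{chart}) give
$$\Big|\int_A{\bf a}(x,\nabla U_k)\cdot\nabla W_1dx\Big|\leq C\mu_k(A)+C\leq C.$$
Since $W_1$ has zero mean on every sphere, $\int_A{\bf a}_0(\nabla P)\cdot\nabla W_1dx=0$. The outward fluxes of
${\bf a}(x,\nabla U_k)$ and ${\bf a}_0(\nabla P)$ through $\p\B_r(y)$ are $-\nu_k(\B_r(y))$ and $-\omega|q|^{n-2}q$. As $W_2$ is radial,
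$$\Big|\int_A\big({\bf a}(x,\nabla U_k)-{\bf a}_0(\nabla P)\big)\cdot\nabla W_2dx\Big|\leq\delta\int_a^b|W_2'|dr\leq C\delta\ell.$$
Replacing ${\bf a}$ by ${\bf a}_0$ produces a further error of at most $C\delta\ell$. Hence
$$\int_A\big({\bf a}_0(\nabla U_k)-{\bf a}_0(\nabla P)\big)\cdot\nabla W dx\leq C(1+\delta\ell).$$
Since $({\bf a}_0(\xi)-{\bf a}_0(\xi'))\cdot(\xi-\xi')\geq2^{2-n}|\xi-\xi'|^n$, this is (\ref{neck1}). By H\"older's inequality,
\be\label{neck3}\int_A|\nabla W|r^{1-n}dx\leq C\ell^{1/p}(1+\delta\ell)^{1/n}\leq C\delta^{1/n}\ell+C\ell^{1/p}.\ee
Young's inequality now gives (\ref{neck2}). \epf

\stat{Proposition 4.3}{Let $(y_k,b_k)$ be a scale. Suppose that $0<a_k=o(b_k)$ and
$\mu_k(\B_{b_k}(y_k)\setminus\B_{a_k}(y_k))\ra0$. Then, for every sufficiently small $\kappa>0$,
\be\label{poho}\big|\nu_k(\B_{a_k}(y_k))\big|^p=\Lambda^{p-1}\int_{\B_{a_k}(y_k)}
\max\Big\{\f{|u_k|}{\theta_k},\kappa\Big\}^{1-p}d\mu_k+o(1).\ee}

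\pf Since $U_k$ is only $C^1$, we use inner variations and convexity (compare \cite{DMS}). Let $X$ be a smooth vector field
with compact support in $\B_{b_k}(y_k)$. By (\ref{chart}), $U_k$ minimizes the convex functional
$V\mapsto\int\mathcal L(x,\nabla V)dx-\int Vd\nu_k$ on this ball among functions with the same boundary values. Compare $U_k$ with $U_k\circ({\rm id}+sX)$, change
variables in the first integral, divide by $|s|$, and let $s\ra0$ from both sides. Since $|\mathcal L(x,\xi)-\mathcal L(x',\xi)|\leq C|x-x'||\xi|^n$, we obtain
\be\label{inner}\Big|\int\big({\bf a}^i\,\p_iX^j\,\p_jU_k-\mathcal L\,{\rm div}X\big)dx-\int X\cdot\nabla U_k\,d\nu_k\Big|
\leq C\|X\|_\infty\int_{\B_{b_k}(y_k)}|\nabla U_k|^ndx.\ee
Here ${\bf a}$ and $\mathcal L$ are evaluated at $(x,\nabla U_k)$. The right side is at most $C\|X\|_\infty\theta_k^p$.

Choose $[a_k',b_k']\subset[a_k,b_k]$ free of exceptional radii, with $\ell_k=\log(b_k'/a_k')\ra\infty$. Define $q_k$ by
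$\omega|q_k|^{n-2}q_k=\nu_k(\B_{a_k}(y_k))$. By Lemma 4.1 $(i)$, Lemma 4.2 applies on the corresponding annulus with a fixed $C_0$ and some $\delta_k\ra0$.
Write $r=|x-y_k|$ and ${\bf e}=(x-y_k)/r$. Take $X=\chi(r)(x-y_k)$, where $\chi$ is smooth and nonincreasing, equals $1$ for $r\leq a_k'$,
vanishes near $b_k'$ and beyond, and satisfies $|r\chi'|\leq C/\ell_k$. Then $\|X\|_\infty\leq b_k$, so the right side of (\ref{inner}) tends to $0$.

Because ${\bf a}\cdot\xi=n\mathcal L$, the first integral in (\ref{inner}) equals
$$\int r\chi'(r)\big(({\bf a}\cdot{\bf e})({\bf e}\cdot\nabla U_k)-\mathcal L\big)dx.$$
By (\ref{chart}) and (\ref{neck3}), we may replace the metric by the Euclidean one and $\nabla U_k$ by $-q_k{\bf e}/r$, with an error $o(1)$.
So this integral equals $-\omega|q_k|^n/p+o(1)$.

The second integral is $\theta_k^p\int h_kX\cdot\nabla u_k\,dv_g$. The term with $\tau_k$ contributes $O(b_k\theta_k^p)=o(1)$.
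The function $\Phi_k=F_k(x,u_k(x))$ is Lipschitz. By (F3) and (\ref{ek}),
$$|\Phi_k|+|\nabla\Phi_k-f_k(x,u_k)\nabla u_k|\leq Ce_k\quad\hbox{almost everywhere.}$$
Since the volume density is Lipschitz, integration by parts gives
$$\int X\cdot\nabla U_k\,d\nu_k=-\theta_k^p\int\Phi_k\,{\rm div}X\,dv_g+o(1).$$
By Lemma 2.1 $(iii)$ and Lemma 4.1 $(ii)$, the measures $p\theta_k^p\Phi_kdv_g$ and $\max\{|u_k|/\theta_k,\kappa\}^{1-p}\mu_k$ differ on
$\B_{b_k}(y_k)$ by $o(1)$ in total variation. Moreover ${\rm div}X$ is bounded, and equals $n$ on $\B_{a_k}(y_k)$. We arrive at
$$\omega|q_k|^n=n\int_{\B_{a_k}(y_k)}\max\{|u_k|/\theta_k,\kappa\}^{1-p}d\mu_k+o(1).$$
Finally $\omega|q_k|^n=\omega^{1-p}|\nu_k(\B_{a_k}(y_k))|^p$ and $n\omega^{p-1}=\Lambda^{p-1}$. \epf

\stat{Lemma 4.4}{Every atom of a limit measure has mass at least $\Lambda/K$.}

\pf Let $m>0$ be the mass of the atom. Apply Proposition 4.3 to the two shrinking balls in (\ref{diag}). By Lemma 4.1 $(ii)$ we get
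$m^p\geq\Lambda^{p-1}K^{1-p}m$. \epf

\subsection{Bubbles}

A {\it bubble} is a scale $(x_k,r_k)$ along which the rescaled measures converge to a nonzero measure without atoms.

\stat{Lemma 4.5}{Let $(x_k,r_k)$ be a bubble with limit measure $\mu^\ast$. After passing to a subsequence, there are a sign $\sigma$,
a number $v\in(0,K]$, heights $\gamma_k$ with $\gamma_k/\theta_k\ra v$, and points $\xi_k=x_k+O(r_k)$ such that
\be\label{height}c\leq r_k^n\gamma_k|f_k(\xi_k,\sigma\gamma_k)|\leq C,\qquad\overline u_k(x_k,r_k)=\sigma\gamma_k+O(\gamma_k^{1-p}),\ee
\be\label{radius}n\log(1/r_k)\leq(1+o(1))\gamma_k^p.\ee
Moreover $\mu^\ast(\R^n)=\Lambda/v$. If $L_k\ra\infty$ slowly enough, the sets
$$\mathcal C_k=\{x\in\B_{L_kr_k}(x_k):|u_k(x)/\theta_k-\sigma v|\leq1/L_k\}$$
satisfy
\be\label{core}\mu_k(\mathcal C_k)\ra\f\Lambda v,\qquad\nu_k(\mathcal C_k)\ra\f{\sigma\Lambda}v,\qquad\int_{\mathcal C_k}u_kf_k(x,u_k)dv_g\ra\Lambda.\ee}

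We call $\mathcal C_k$ the {\it core} of the bubble, and we always take $L_k\leq\theta_k$.

\medskip
\pf Some compact subset of $\R^n\setminus S^\ast$ has positive $\mu^\ast$-measure. By Lemma 4.1 $(ii)$ we can therefore find points $\xi_k$ with
$$|\xi_k-x_k|\leq Cr_k,\quad d_k(\xi_k)\geq cr_k,\quad\kappa\theta_k\leq|u_k(\xi_k)|\leq K\theta_k,\quad r_k^n\theta_k|h_k(\xi_k)|\geq c.$$
Write $u_k(\xi_k)=\sigma\gamma_k$ with $\gamma_k>0$, and pass to a subsequence along which $\sigma$ is constant and $\gamma_k/\theta_k\ra v$. Since $r_k^n\theta_k^n\ra0$,
Lemma 4.1 $(i)$ and $(iii)$ give (\ref{height}). Then (\ref{radius}) follows from Lemma 2.1 $(ii)$.

By Lemma 4.1 $(iii)$, $u_k(x_k+r_k\cdot)/\theta_k\ra\sigma v$ locally uniformly off $S^\ast$. Since $\mu^\ast(S^\ast)=0$, we get
$\mu_k(\mathcal C_k)\ra m:=\mu^\ast(\R^n)$ when $L_k\ra\infty$ slowly. On $\mathcal C_k$ we have $\sigma f_k(x,u_k)>0$, and the term with $\tau_k$ is
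negligible by Lemma 4.1 $(ii)$. So $\nu_k(\mathcal C_k)\ra\sigma m$ and $\int_{\mathcal C_k}u_kf_k(x,u_k)dv_g\ra vm$.
Proposition 4.3, applied to the two growing balls in (\ref{diag}), gives $m^p=\Lambda^{p-1}v^{1-p}m$. Hence $m=\Lambda/v$. \epf

\stat{Lemma 4.6}{Let $(y_k,\rho_k')$ be a scale. Suppose that $0<\rho_k=o(\rho_k')$ and $\liminf_k\mu_k(\B_{\rho_k}(y_k))>0$.
Then, along a subsequence, there is a bubble $(x_k,r_k)$ with $|x_k-y_k|+r_k=o(\rho_k')$.}

\pf We use the point-picking argument known as Hofer's lemma. Fix $\delta>0$ smaller than both $\Lambda/K$ and the given lower limit. Let $r(x)$ be the least radius with
$\mu_k(\B_{r(x)}(x))=\delta$, and let $L_k=(\rho_k'/\rho_k)^{1/2}$. Start at $y_k$, where $r(y_k)\leq\rho_k$. Whenever the current point $x$ admits
$x'\in\B_{L_kr(x)}(x)$ with $r(x')<r(x)/2$, move to $x'$. For fixed $k$ the density of $\mu_k$ is bounded, so the process stops at some point $x_k$.
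With $r_k=r(x_k)$, we have $r_k\leq\rho_k$ and $|x_k-y_k|\leq2L_k\rho_k$.

A limit measure at $(x_k,r_k)$ gives mass at least $\delta$ to the closed unit ball, and at most $\delta$ to every open ball of radius $1/2$.
By Lemma 4.4 it has no atoms. \epf

Two bubbles $(x_k,r_k)$ and $(x_k',r_k')$ are {\it separated} if $|x_k-x_k'|/(r_k+r_k')\ra\infty$. If they are not, then along a subsequence
\be\label{equiv}cr_k\leq r_k'\leq Cr_k,\qquad|x_k-x_k'|\leq Cr_k,\ee
for otherwise the smaller bubble would create an atom in the limit measure of the larger one.

Separated bubbles have disjoint cores if $L_k$ grows slowly. By (\ref{core}) and (\ref{ek}), the size of a family of pairwise separated bubbles is bounded.
Hence, after passing to a subsequence, any such family, including the empty one, can be enlarged to a {\it maximal family}. By this we mean that no bubble, along any further subsequence,
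is separated from all of its members. Maximality is inherited by subsequences.

\section{Quantization}

\subsection{The neck around one bubble}

We first show that a bubble surrounded by little additional mass is in fact surrounded by none.

\stat{Lemma 5.1}{Let $(x_k,r_k)$ be a bubble, with $\sigma$, $v$ and $\gamma_k$ as in Lemma 4.5, and let $\ep>0$. There are $\delta,\alpha>0$ with the following property.
Suppose that, along a subsequence,
$$r_k=o(\rho_k),\qquad\rho_k\leq\varrho_k(\ep),\qquad\limsup_{k\ra\infty}\mu_k(\B_{\rho_k}(x_k))\leq\f\Lambda v+\delta.$$
Then the following hold, with $d_k$ taken with respect to the centers $x_k$.

\noindent $(i)$ $\sigma\overline u_k(x_k,\rho_k)\geq c\gamma_k$ for large $k$.

\noindent $(ii)$ Let $L\geq1$. For large $k$, if $r_k\leq r\leq\rho_k$, $|x-x_k|\leq Lr$ and $d_k(x)\geq r/L$, then $\sigma u_k(x)\geq c\gamma_k$ and
\be\label{decay}r^n\gamma_k\big(|f_k(x,u_k(x))|+|h_k(x)|\big)\leq C_L\big((r_k/r)^\alpha+r^n\gamma_k^n\big).\ee
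In particular, if $r_k=o(t_k)$ and $t_k\leq\rho_k$, every limit measure at $(x_k,t_k)$ is purely atomic.

\noindent $(iii)$ $\mu_k(\B_{\rho_k/2}(x_k))\ra\Lambda/v$.

\noindent $(iv)$ If $\mu_k(\B_{\rho_k}(x_k))\ra\Lambda/v$, then
$\sigma\overline u_k(x_k,\rho_k)=\gamma_k-n\gamma_k^{1-p}\log(\rho_k/r_k)+o(\gamma_k)$.}

\pf Replacing $u_k$ by $-u_k$ and $f_k(x,t)$ by $-f_k(x,-t)$, we may assume that $\sigma=1$. The sequence $\gamma_k$ is a level. Using it in place of $\theta_k$
leaves the scales unchanged and multiplies $\mu_k$ by $v+o(1)$. So, after changing $\ep$, we may assume that $\theta_k=\gamma_k$, $v=1$ and $n\ep<1$.

\step{Step 1. The slope of the spherical mean.}

Choose $L_0$ so large that $\nu_k(\B_{L_0r_k}(x_k))\geq\Lambda-\delta$ for large $k$. Since $\mu_k(\B_{\rho_k}(x_k))\leq\Lambda+2\delta$, we get
$$|\nu_k(\B_r(x_k))-\Lambda|\leq4\delta\quad{\rm for}\quad L_0r_k\leq r\leq\rho_k.$$
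Recall that $\Lambda=\omega n^{n-1}$. We apply (\ref{neck2}) with $q=n$ on each of the at most $I+1$ intervals of non-exceptional radii in $[L_0r_k,r]$. Across the exceptional intervals,
and on $[r_k,L_0r_k]$, we use Lemma 4.1 $(iii)$. Together with (\ref{height}), this gives
\be\label{slope}\big|\overline U_k(x_k,r)-\gamma_k^p+ns\big|\leq\eta\,ns+C,\qquad s=\log\f r{r_k},\quad r_k\leq r\leq\rho_k.\ee
Here $\eta=C_\ep\delta^{1/n}$, with $C_\ep$ independent of $\delta$, and $C$ is independent of $k$ and $r$. By (\ref{radius}) and $\rho_k\leq\varrho_k(\ep)$,
\be\label{length}ns\leq(1-n\ep+o(1))\gamma_k^p.\ee
We take $\delta$ so small that $\eta\leq n\ep/4$. Then (\ref{slope}) and (\ref{length}) give $(i)$. Under the assumption of $(iv)$, (\ref{slope}) holds for every $\eta>0$, which gives $(iv)$.

\step{Step 2. Decay of the density.}

Let $x$ and $r$ be as in $(ii)$, and write $u_k(x)=\gamma_k(1-\beta)$. By (\ref{slope}) and Lemma 4.1 $(iii)$,
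$$|\gamma_k^p\beta-ns|\leq\eta\,ns+C_L.$$
By (\ref{length}), $\beta\leq\beta_0:=1-n\ep/2$ for large $k$. So $u_k(x)\geq c\gamma_k$. Define $\alpha$ by $(1-\beta_0)^p=1-(1+4\alpha)\beta_0$. Then $\alpha>0$ because $p>1$, and by convexity
$$(1-\beta)^p\leq1-(1+4\alpha)\beta\quad{\rm for}\quad0\leq\beta\leq\beta_0.$$
Decrease $\delta$ so that $(1+4\alpha)(1-\eta)\geq1+2\alpha$ and $\delta<\Lambda/K$. We obtain
$$u_k(x)^p\leq\gamma_k^p-(1+2\alpha)ns+C_L.$$
This also holds when $\beta<0$, since then $s$ and $\gamma_k^p|\beta|$ are bounded. By Lemma 2.1 $(i)$ and (\ref{height}),
$$f_k(\xi_k,u_k(x))\leq C_Le^{-(1+\alpha)ns}f_k(\xi_k,\gamma_k)\leq C_L\gamma_k^{-1}r^{-n}(r_k/r)^\alpha.$$
By (F3), $|f_k(x,u_k(x))|+|h_k(x)|\leq Cf_k(\xi_k,u_k(x))+C\gamma_k^{n-1}$. This proves (\ref{decay}). Taking $r=t_k$, we see that the rescaled densities tend to $0$ locally uniformly off $S^\ast$.
So $(ii)$ holds.

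\step{Step 3. The mass of the neck.}

It suffices to prove $(iii)$ along a subsequence of any given subsequence. By (\ref{decay}), the spheres about $x_k$ with non-exceptional radii in $[Lr_k,\rho_k]$
carry a total mass of at most $CL^{-\alpha}+o(1)$. It remains to consider, for each $i$, the set
$$A_k=\{x\in\B_{\rho_k/2}(x_k):s_k/2\leq|x-x_k|\leq2s_k\},\qquad s_k=|z_{i,k}-x_k|.$$
If $s_k=O(r_k)$, then $A_k\subset\B_{Lr_k}(x_k)$ for $L$ large. Otherwise we may assume that $r_k=o(s_k)$, and we put $t_k=\min\{\rho_k,4s_k\}$.
A limit measure $\mu^\ast$ at $(x_k,t_k)$ is purely atomic, and satisfies $\mu^\ast(\{0\})\geq\Lambda$ and $\mu^\ast(\B_1(0))\leq\Lambda+\delta$. Since $\delta<\Lambda/K$,
Lemma 4.4 shows that $\mu^\ast$ vanishes on $\B_1(0)\setminus\{0\}$. The rescaled sets $A_k$ lie in $\{1/8\leq|x|\leq1/2\}$, so $\mu_k(A_k)\ra0$.

We conclude that $\limsup_k\mu_k(\B_{\rho_k/2}(x_k))\leq\Lambda+CL^{-\alpha}$ for all large $L$. The lower bound $\Lambda$ comes from the bubble itself. \epf

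\subsection{Exclusion of clusters}

Fix a maximal family of bubbles $(x_{j,k},r_{j,k})$, $1\leq j\leq m$, with data $\sigma_j$, $v_j$, $\gamma_{j,k}$ and disjoint cores $\mathcal C_{j,k}$.

\stat{Proposition 5.2}{$(i)$ For every $j$ and every $\ep>0$,
$\mu_k\big(\B_{\varrho_k(\ep)}(x_{j,k})\setminus\mathcal C_{j,k}\big)\ra0$.

\noindent $(ii)$ For every scale $(y_k,\rho_k)$, $\mu_k\big(\B_{\rho_k}(y_k)\setminus\bigcup_j\mathcal C_{j,k}\big)\ra0$.

\noindent $(iii)$ $n\log(1/r_{j,k})=(1+o(1))\gamma_{j,k}^p$ for every $j$, and $\log|x_{i,k}-x_{j,k}|=o(\theta_k^p)$ for $i\neq j$.}

\pf {\it Step 1. Proof of $(i)$.} Let $\ep$ be so small that $r_{j,k}=o(\varrho_k(2\ep))$ for all $j$. Let $\delta$ be the smallest of the numbers given by Lemma 5.1 for these bubbles. Define
$$\rho_{j,k}=\sup\big\{r\leq\varrho_k(\ep):\mu_k(\B_r(x_{j,k}))\leq\Lambda/v_j+\delta\big\}.$$
By Lemma 4.5, $r_{j,k}=o(\rho_{j,k})$. We claim that $\rho_{j,k}=\varrho_k(\ep)$ for all $j$ and all large $k$. Given the claim, Lemma 5.1 $(iii)$ and (\ref{core})
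yield $(i)$ with $2\ep$ in place of $\ep$. As $\ep$ is arbitrarily small, this proves $(i)$.

Suppose that the claim fails. After relabeling and passing to a subsequence,
$$\rho_k:=\rho_{1,k}=\min_j\rho_{j,k}<\varrho_k(\ep),\qquad\mu_k(\B_{\rho_k}(x_{1,k}))=\Lambda/v_1+\delta.$$
Let $\mu^\ast$ be a limit measure at $(x_{1,k},\rho_k)$. By Lemma 5.1 $(ii)$ and $(iii)$, it is purely atomic and $\mu^\ast(\{0\})=\Lambda/v_1$. The closed unit ball has mass at least
$\Lambda/v_1+\delta$. Hence $\mu^\ast$ has at least two atoms.

Let $\zeta$ be an atom. By (\ref{diag}) and Lemma 4.6, there is a bubble with radius $o(\rho_k)$ and center $x_{1,k}+\rho_k\zeta+o(\rho_k)$. By maximality and (\ref{equiv}),
along a subsequence there is an index $j$ with
$$r_{j,k}=o(\rho_k),\qquad x_{j,k}=x_{1,k}+\rho_k\zeta+o(\rho_k).$$
Since $\rho_k\leq\rho_{j,k}$, Lemma 5.1 applies to this bubble with the radius $\rho_k$. It gives
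\be\label{atom}\mu^\ast(\{\zeta\})=\Lambda/v_j,\qquad\sigma_j\overline u_k(x_{j,k},\rho_k)\geq c\theta_k.\ee
Let $\mathcal J$ be the set of indices obtained in this way, one for each atom. By Lemma 4.1 $(iii)$, the means $\overline u_k(x_{j,k},\rho_k)$, $j\in\mathcal J$,
differ by $O(\theta_k^{1-p})$. So (\ref{atom}) shows that the signs $\sigma_j$, $j\in\mathcal J$, are all equal.

Now apply Proposition 4.3 with center $x_{1,k}$ and the radii $L_k\rho_k$ and $L_k^2\rho_k$ of (\ref{diag}). By (\ref{atom}) and (\ref{core}), the cores $\mathcal C_{j,k}$, $j\in\mathcal J$, carry
all of the mass of these balls, up to $o(1)$. As their signs agree, (\ref{poho}) becomes in the limit
$$\Big(\sum_{j\in\mathcal J}\f\Lambda{v_j}\Big)^p=\Lambda^{p-1}\sum_{j\in\mathcal J}v_j^{1-p}\f\Lambda{v_j}=\sum_{j\in\mathcal J}\Big(\f\Lambda{v_j}\Big)^p.$$
This is impossible, because $p>1$ and $\mathcal J$ has at least two elements. The claim is proved.

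\step{Step 2. Proof of $(ii)$.}

Let $\rho_k\leq\varrho_k(\ep)$, and suppose that the mass in $(ii)$ is bounded away from zero along a subsequence. By Lemma 4.6, maximality and (\ref{equiv}), along a further subsequence
$|x_{j,k}-y_k|=o(\varrho_k(\ep/2))$ for some $j$. Then $\B_{\rho_k}(y_k)\subset\B_{\varrho_k(\ep/2)}(x_{j,k})$, which contradicts $(i)$.

\step{Step 3. Proof of $(iii)$.}

Let $\ep$ be small and $\rho_k=\varrho_k(\ep)$. By $(i)$ and Lemma 5.1 $(iv)$,
$$\sigma_j\f{\overline u_k(x_{j,k},\rho_k)}{\gamma_{j,k}}=1-\f{n\log(1/r_{j,k})}{\gamma_{j,k}^p}+\f{n\ep}{v_j^p}+o(1).$$
The ball $\B_{\rho_k}(x_{j,k})$ contains a point where $d_k\geq c\rho_k$. At this point $|u_k|^p\leq C\ep\theta_k^p+C$, by (\ref{grad}) and (\ref{RZ}). By Lemma 4.1 $(iii)$,
the left side above is therefore at most $C\ep^{1/p}+o(1)$ in absolute value, with $C$ independent of $\ep$. Letting $\ep\ra0$ gives the first assertion.

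If $|x_{i,k}-x_{j,k}|\leq\varrho_k(\ep)$ along a subsequence, with $i\neq j$ and $\ep$ small, then
$\mathcal C_{i,k}\subset\B_{\varrho_k(\ep/2)}(x_{j,k})\setminus\mathcal C_{j,k}$ for large $k$. This contradicts $(i)$ and (\ref{core}). \epf

\section{Completion of the proof of Theorem 1.1}

Divide the sequences $\theta_{l,k}$ of Lemma 2.3 into classes, two of them being in the same class if their ratio has a finite positive limit. Choose one sequence in each class; it is a level.
For each of these levels and each $x^\ast\in\mathcal S$, choose a maximal family of bubbles. This requires passing to a subsequence finitely many times.
Number all the bubbles obtained from $1$ to $N$, with centers $x_{j,k}$, signs $\sigma_j$, heights $\gamma_{j,k}$ and cores $\mathcal C_{j,k}$.
For large $k$ the cores are pairwise disjoint, since $|u_k|$ has different orders of magnitude on cores of different classes. Let $\mathcal C_k$ now denote their union.
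Assertion $(ii)$ of the theorem follows from Proposition 5.2 $(iii)$.

\step{Step 1. Proof of $(i)$ and $(iv)$.}

Let $\theta_k$ be one of the chosen levels, and let $E_k'$ be the part of $E_k$ coming from its class. On $E_k'$ we have $c\theta_k\leq|u_k|\leq C\theta_k$.
By (\ref{grad}) and (\ref{RZ}), for some $\ep>0$ and all large $k$ the set $E_k'$ is covered by the balls of radius $\varrho_k(\ep)$ about the points $z_{i,k}$.
Proposition 5.2 $(ii)$ gives $\mu_k(E_k'\setminus\mathcal C_k)\ra0$, and hence $\int_{E_k'\setminus\mathcal C_k}|u_kh_k|dv_g\ra0$.
Also $\int_{E_k'}(1+|u_k|^n)dv_g\ra0$. Summing over the classes and using (\ref{levels}), we obtain
\be\label{noneck}\limsup_{k\ra\infty}\int_{\{|u_k|\geq t\}\setminus\mathcal C_k}e_kdv_g\leq Ce^{-t}\quad\hbox{for all }t\geq0.\ee
Thus the functions $e_k{\bf 1}_{M\setminus\mathcal C_k}$ are uniformly integrable. Since ${\rm vol}(\mathcal C_k)\ra0$, Vitali's theorem and (\ref{core}) give
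$$\pm\int_Mu_k^\pm f_k(x,u_k)dv_g\ra\pm\int_Mu_\infty^\pm f_\infty(x,u_\infty)dv_g+N_\pm\Lambda.$$
Testing (\ref{eq}) with $\pm u_k^\pm$ and (\ref{limit}) with $\pm u_\infty^\pm$, we get the first part of $(i)$. By Lemma 2.1 $(iii)$, $|F_k(x,u_k)|\leq\eta e_k+C_\eta$ for every $\eta>0$.
So these functions are uniformly integrable too, and $\int_MF_k(x,u_k)dv_g\ra\int_MF_\infty(x,u_\infty)dv_g$. This completes the proof of $(i)$.

If $N=0$, then the $e_k$ are uniformly integrable on $M$. By Proposition 3.3 $(i)$, $R_k$ is bounded away from zero. Hence $u_k$ and $h_k$ are bounded, and $(iv)$ follows from (\ref{reg}).

\step{Step 2. Proof of $(iii)$.}

Write $m_{j,k}=m_{x_{j,k},\gamma_{j,k}}$, and put
$$w_k=u_\infty+\sum_{j=1}^N\sigma_jm_{j,k},\qquad\mathcal E=\int_M|\nabla_gu_\infty|^ndv_g+N\Lambda.$$
By $(i)$, $\int_M|\nabla_gu_k|^ndv_g\ra\mathcal E$. Let $B_{j,k}(s)$ be the geodesic ball with center $x_{j,k}$ and radius $\exp(-s\gamma_{j,k}^p)$. Then
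$m_{j,k}=n\gamma_{j,k}\int_0^{1/n}{\bf 1}_{B_{j,k}(s)}ds$, so
$$\int_M|\nabla_gu_k|^{n-2}\langle\nabla_gu_k,\nabla_gm_{j,k}\rangle dv_g=n\int_0^{1/n}\Big(\gamma_{j,k}\int_{B_{j,k}(s)}h_kdv_g\Big)ds.$$
By (\ref{small}), the quantity in parentheses is at most $Cs^{-1/p}$ in absolute value. For fixed $s\in(0,1/n)$, Proposition 5.2 $(iii)$ shows that $B_{j,k}(s)$ contains $\mathcal C_{j,k}$ for large $k$.
So this quantity tends to $\sigma_j\Lambda$, by Proposition 5.2 $(i)$ and (\ref{core}). By dominated convergence the whole integral tends to $\sigma_j\Lambda$.
By Proposition 3.3 $(iii)$, $|\nabla_gu_k|^{n-2}\nabla_gu_k$ converges weakly in $L^p$ to $|\nabla_gu_\infty|^{n-2}\nabla_gu_\infty$. Therefore
\be\label{pair}\int_M|\nabla_gu_k|^{n-2}\langle\nabla_gu_k,\nabla_gw_k\rangle dv_g\ra\mathcal E.\ee

Next, (\ref{vol}) gives $\int_M|\nabla_gm_{j,k}|^ndv_g\leq\Lambda+o(1)$. Fix a small $\ep>0$, and let $A_{j,k}$ be the ball $B_{j,k}(\ep)$ with all the balls $B_{i,k}(\ep)$ for which
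$\gamma_{i,k}/\gamma_{j,k}\ra\infty$ removed. By $(ii)$, these sets are pairwise disjoint for large $k$, and their volumes tend to zero. Using (\ref{vol}) outside $B_{j,k}(\ep)$, and
$|\nabla_gm_{j,k}|^n\leq C\exp(\gamma_{j,k}^p)$ on the removed balls, we get
$$\int_{M\setminus A_{j,k}}|\nabla_gm_{j,k}|^ndv_g\leq C\ep+o(1).$$
So, up to an error $C\ep^{1/n}+o(1)$ in $L^n$, the field $\nabla_gw_k$ equals $\sigma_j\nabla_gm_{j,k}$ on each $A_{j,k}$ and $\nabla_gu_\infty$ elsewhere. Letting $\ep\ra0$, we find
\be\label{upper}\limsup_{k\ra\infty}\int_M|\nabla_gw_k|^ndv_g\leq\mathcal E.\ee
For $n\geq2$ one has the convexity inequality
$$c|\xi'-\xi|^n\leq|\xi'|^n-|\xi|^n-n|\xi|^{n-2}\langle\xi,\xi'-\xi\rangle.$$
Integrate it with $\xi=\nabla_gu_k$ and $\xi'=\nabla_gw_k$. By (\ref{pair}) and (\ref{upper}), $\nabla_g(u_k-w_k)\ra0$ in $L^n$. Since $m_{j,k}\ra0$ and $u_k\ra u_\infty$ in $L^n$,
assertion $(iii)$ follows. Theorem 1.1 is proved. \epf

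\section{Proofs of Theorem 1.2 and of the corollaries}

We use Trudinger's weak Harnack inequality \cite{Trudinger2}. If $u\geq0$ is a continuous weak supersolution of $\Delta_{n,g}u+\tau u^{n-1}=0$ on $M$ and $\tau$ is bounded, then on small balls
\be\label{harnack}\|u\|_{L^1(B_{2r}(y))}\leq Cr^n\inf_{B_r(y)}u,\ee
where $C$ depends only on $(M,g)$ and $\|\tau\|_\infty$. In particular such a function is positive everywhere or identically zero.

\medskip
\noindent{\it Proof of Theorem 1.2.} If $\lambda_\infty=0$, testing (\ref{limit}) with $u_\infty$ gives $u_\infty\equiv0$. So suppose that $\lambda_\infty>0$, $N\geq1$ and
$u_\infty\not\equiv0$. By (\ref{harnack}), $u_\infty>0$, and there is $b>0$ with
\be\label{floor}u_k\geq2b\quad\hbox{on $M$, for large $k$.}\ee
Let $\theta_k=\max_Mu_k=u_k(x_k)\ra\infty$. We may assume that $x_k$ converges and that $\theta_k$ is a level, and we work in the chart at the limit of $x_k$. Put
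$$\phi_k(t)=f_k(x_k,t),\qquad r_k^{-n}=\theta_k\phi_k(\theta_k).$$
By (F4) and $\lambda_\infty>0$,
\be\label{rk}n\log(1/r_k)=\theta_k^p+o(\theta_k^{p-1}).\ee
We shall derive two incompatible estimates for the mass near $x_k$.

\step{Step 1. The highest bubble.}

By Lemma 2.1 $(i)$ and (F3), $\theta_k|h_k|+e_k\leq Cr_k^{-n}$ on $M$. Hence $R_k\geq cr_k$, and $|\nabla_gu_k|\leq Cr_k^{-1}\theta_k^{1-p}$ by (\ref{grad}). It follows that
\be\label{top}u_k^p\geq\theta_k^p-C\quad{\rm and}\quad\min\{\phi_k(u_k),h_k\}\geq c\theta_k^{-1}r_k^{-n}\quad{\rm on}\quad\B_{r_k}(x_k).\ee
So, along a subsequence, $(x_k,r_k)$ is a bubble. Include it in a maximal family. By Proposition 5.2 $(i)$, Lemma 5.1 applies to it with $\rho_k=\varrho_k(\ep)$ for a small $\ep$.

Choose a non-exceptional radius $s_k\in[r_k\theta_k^{2/\alpha},Cr_k\theta_k^{2/\alpha}]$, and let $t_k$ be the maximum of $u_k$ on $\p\B_{s_k}(x_k)$. By Lemma 5.1 $(ii)$, $t_k\geq c\theta_k$.
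Thus $\phi_k$ is increasing on $[t_k,\infty)$, and is at least $\exp(c\theta_k^p)$ there. By (F3) and (\ref{decay}),
\be\label{edge}s_k^n\phi_k(t_k)\leq C\theta_k^{-3}.\ee
For $t\geq t_k$, set
$$\Omega_k(t)=\{x\in\B_{s_k}(x_k):u_k(x)>t\},\qquad V(t)={\rm vol}(\Omega_k(t)),\qquad Q(t)=\int_{\Omega_k(t)}\phi_k(u_k)dv_g.$$
On $\Omega_k(t_k)$, both $h_k$ and $f_k(x,u_k)$ equal $(1+O(\theta_k^{-2}))\phi_k(u_k)$. Comparing (\ref{top}) with (\ref{edge}), we see that $\B_{r_k}(x_k)\subset\Omega_k(t_k)$.
Hence $Q_k:=Q(t_k)\geq c/\theta_k$.

\step{Step 2. A lower bound for $Q_k$.}

For $t\geq t_k$ and $\eta>0$, let $\psi$ equal $\min\{(u_k-t)^+,\eta\}$ in $\B_{s_k}(x_k)$ and $0$ outside. Testing the equation with $\psi$ gives
$\int_M|\nabla_g\psi|^ndv_g\leq(1+O(\theta_k^{-2}))\eta Q(t)$. On $\B_{s_k}(x_k)$ the metric agrees with the constant metric $g(x_k)$ up to a factor $1+O(s_k)$. So the coarea formula,
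the Euclidean isoperimetric inequality and H\"older's inequality give
$$(1-Cs_k)n^{1/p}\omega^{1/n}\int_t^{t+\eta}V^{1/p}dt'\leq\int_M|\nabla_g\psi|dv_g\leq\big(V(t)-V(t+\eta)\big)^{1/p}\|\nabla_g\psi\|_{L^n}.$$
Divide by $\eta$, let $\eta\ra0$, and raise to the power $p$. Since $n\omega^{p-1}=\Lambda^{p-1}$, we get for almost every $t\in(t_k,\theta_k)$
$$(1-C\theta_k^{-2})\Lambda^{p-1}V(t)\leq-V'(t)Q(t)^{p-1}.$$
The function $Q$ is nonincreasing, and $Q'=\phi_kV'$ almost everywhere. Therefore
$$Q_k^p\geq-\int_{t_k}^{\theta_k}(Q^p)'dt\geq(1-C\theta_k^{-2})p\Lambda^{p-1}\int_{\Omega_k(t_k)}\Big(\int_{t_k}^{u_k}\phi_k(t)dt\Big)dv_g.$$
By (F4), $\phi_k'\leq p\theta_k^{p-1}(1+o(\theta_k^{-1}))\phi_k$ on $[t_k,\theta_k]$. Using this and (\ref{edge}), we obtain
$$Q_k^p\geq(1-o(\theta_k^{-1}))\Lambda^{p-1}\theta_k^{1-p}\big(Q_k-C\theta_k^{-3}\big).$$
Since $Q_k\geq c/\theta_k$, it follows that
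\be\label{Qlow}\theta_kQ_k\geq\Lambda\big(1-o(\theta_k^{-1})\big).\ee

\step{Step 3. An upper bound for $Q_k$.}

Let
$$\ell_k=\log\f{\theta_k^{-2}}{2s_k},\qquad\chi=\min\Big\{1,\ \f1{\ell_k}\log^+\f{\theta_k^{-2}}{d_g(\cdot,x_k)}\Big\}.$$
Then $\chi=1$ on $\Omega_k(t_k)$. By (\ref{rk}), $n\ell_k=\theta_k^p(1+o(\theta_k^{-1}))$. So (\ref{vol}) gives
$$\int_M|\nabla_g\chi|^ndv_g\leq\ell_k^{-n}(\omega\ell_k+C)=\Lambda\theta_k^{-n}\big(1+o(\theta_k^{-1})\big).$$
In view of (\ref{floor}), we may test the equation with $\chi^n(u_k-b)^{1-n}$. By Young's inequality,
$$\int_M\f{h_k\chi^n}{(u_k-b)^{n-1}}dv_g\leq\int_M\Big(n\f{\chi^{n-1}|\nabla_gu_k|^{n-1}}{(u_k-b)^{n-1}}|\nabla_g\chi|
-(n-1)\f{\chi^n|\nabla_gu_k|^n}{(u_k-b)^n}\Big)dv_g\leq\int_M|\nabla_g\chi|^ndv_g.$$
We have $f_k(x,u_k)\geq0$ and $u_k\leq2(u_k-b)$, and the support of $\chi$ has volume $O(\theta_k^{-2n})$. Hence the left side is at least
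$(1-C\theta_k^{-2})(\theta_k-b)^{1-n}Q_k-C\theta_k^{-2n}$. We conclude that
$$\theta_kQ_k\leq\Lambda\Big(1-\f b{\theta_k}\Big)^{n-1}\big(1+o(\theta_k^{-1})\big)=\Lambda\Big(1-\f{(n-1)b}{\theta_k}+o(\theta_k^{-1})\Big).$$
This contradicts (\ref{Qlow}). Hence $u_\infty\equiv0$, and the limit of the energy is given by Theorem 1.1 $(i)$. \epf

\noindent{\it Proof of Corollary 1.3.} Let $M$ be the double of $\overline\Omega$, with the smooth structure given by a geodesic collar. The doubled metric is Lipschitz.
Extend $\tau_k$ and $f_k(\cdot,t)$ evenly across $\p\Omega$, and extend $u_k$ oddly to a function $\tilde u_k$. Then (F1)-(F3) hold on $M$.

We check that $\tilde u_k$ solves (\ref{eq}) on $M$. Split a test function into its even and odd parts. For the even part, both sides of the weak formulation vanish, because $f_k$ is odd in $t$.
The odd part vanishes on $\p\Omega$, so it is admissible for the equation in $\Omega$.

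Now apply Theorem 1.1 to $\tilde u_k$. The limit is odd, and
$$\int_M|\nabla_g\tilde u_k^+|^ndv_g=\int_M|\nabla_g\tilde u_k^-|^ndv_g=\int_\Omega|\nabla_gu_k|^ndv_g.$$
The same identities hold for the limit, so $N_+=N_-$. The corollary follows with $N=N_+$. \epf

\noindent{\it Proof of Corollary 1.4.} Let $u_k$ be a sequence in the given set, with parameters $\lambda_k$. Since $t^{p-1}e^{t^p}\geq ct^{n-1}$ for $t\geq0$, integrating the equation over $M$
shows that $\lambda_k$ is bounded. So Theorems 1.1 and 1.2 apply along a subsequence. As $\beta$ is not a multiple of $\Lambda$, we must have $N=0$. Thus $u_k\ra u_\infty$ in $C^1(M)$, and
$u_\infty\geq0$ has energy $\beta$. In particular $u_\infty\not\equiv0$, which forces $\lambda_\infty>0$. Finally $u_\infty>0$ by (\ref{harnack}). \epf

\end{document}
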